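# Unipotent gluings and the linearity of 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated 3-manifold group is linear over $\mathbb R$. The case that remained open was that of closed graph manifolds without a metric of nonpositive curvature. We show that the fundamental group of any closed non-geometric graph manifold has a finite index subgroup which embeds in $\mathrm{GL}_6(\mathbb Q[\tau])$. The representation is explicit, and is assembled from $2\times2$ unipotent blocks. The same method shows that a tubular group is linear if and only if it is residually finite. In particular, Gersten's free-by-cyclic group is linear.

*Keywords:* linear groups, 3-manifold groups, graph manifolds, unipotent elements, graphs of groups, tubular groups.

*MSC 2020:* 57K30, 20E06, 20H20, 20F65.

## Introduction

### Linear representations of 3-manifold groups

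Thurston asked whether every finitely generated 3-manifold group embeds in $\mathrm{GL}_4(\mathbb R)$ [Ki, Problem 3.33]. Button [Bu1] found a closed graph manifold whose group has no faithful four-dimensional representation over any field. The question that survives is the following one (see [AFW, Chapter 7]).

**Problem 1.** *Is every finitely generated 3-manifold group linear?*

Several consequences of linearity were established long ago by other means. These groups are residually finite [He], and virtually residually $p$ for almost all primes $p$ [AF]. The aim of this article is to answer Problem 1 positively.

In what follows, a **graph manifold** is a closed, orientable, irreducible 3-manifold whose JSJ pieces are all Seifert fibred, and which is neither Seifert fibred nor a Sol manifold.

### What cubulation gives, and where it stops

The groups of geometric 3-manifolds are classically linear. The theory of special cube complexes of Wise [Wi] and Agol [Ag] reaches much further. Through it, Przytycki and Wise obtained linearity over $\mathbb Z$ for non-geometric manifolds with a hyperbolic JSJ piece [PW2] and for the analogues of graph manifolds with boundary [PW1]. Liu [Li] obtained it for graph manifolds carrying a Riemannian metric of nonpositive curvature.

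Many graph manifolds carry no such metric [Le]. The mapping torus of a Dehn twist on a closed surface of genus at least two is an example [KL1]. Their groups are not virtually special [Li], and to our knowledge their linearity was the open case of Problem 1. Douba [Do1, Do2] showed that a faithful complex representation of such a group, if it exists, must contain nontrivial unipotent matrices.

### The main results

Let $\tau$ be an indeterminate.

**Theorem 2** (Theorem 3.6). *The fundamental group of a graph manifold has a finite index subgroup which embeds in $\mathrm{GL}_6(\mathbb Q[\tau])$, and hence in $\mathrm{GL}_6(\mathbb R)$.*

There is no curvature hypothesis, and the dimension does not depend on the manifold. Together with the results recalled above, this solves Problem 1.

**Theorem 3** (Theorem 6.1). *Every finitely generated 3-manifold group embeds in $\mathrm{GL}_N(\mathbb R)$ for some $N$.*

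### The role of unipotent blocks

Our unipotent blocks resemble a device of Djament, Touzé and Vespa [DTV, §4.4], itself inspired by Steinberg. They encode a morphism $f$ of an additive category by the automorphism
$$u[f]=\begin{pmatrix}1&0\\ f&1\end{pmatrix}.$$
This is additive in $f$, and $u[f]$ is intertwined with $u[gf]$. In a functor of finite type with finite-dimensional values, these relations force the eigenvalues to be roots of unity. The functor then separates into a part of finite nature and a unipotent, polynomial part.

We adopt their notation for the blocks with which we construct representations. We pass to a finite cover of the manifold, and each JSJ torus is made to act by a sum of blocks $z\mapsto u[\ell(z)]$, where $\ell$ is a linear form. The conjugacy of $u[b]$ and $u[sb]$ restricts the eigenvalues in [DTV]. Here it is the source of flexibility: a block depends only on the *slope* of $\ell$, so it can be rescaled each time it crosses a torus. The conditions for gluing the Seifert pieces then reduce to one equation per piece, and these equations can always be solved in a cover.

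The glued representation need not be faithful. We make it so by bending along the tori and examining a leading coefficient in $\tau$. This last technique is classical and goes back to Nisnevich [Ni], Wehrfritz [We] and Shalen [Sh].

### Application to tubular groups

A *tubular group* is the fundamental group of a finite graph of groups with vertex groups $\mathbb Z^2$ and edge groups $\mathbb Z$. The residually finite ones were characterised by Hoda, Wise and Woodhouse [HWW].

**Theorem 4** (Theorem 7.2 and Corollary 7.3). *A tubular group is linear if and only if it is residually finite. Gersten's group $F_3\rtimes\mathbb Z$ embeds in $\mathrm{GL}_8(\mathbb Q[\tau])$.*

Gersten's group [Ge] is not CAT(0). Button [Bu2] proved that it is not linear in positive characteristic. As far as we know, its linearity in characteristic zero was open.

### What is not proved

Our proof uses the transcendence of $\tau$ in an essential way. We do not know whether all graph manifold groups are linear over $\mathbb Z$, or over a number field. Nor do we know whether 6 is the least possible dimension in Theorem 2.

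**Conventions.**

- $K$ is a field of characteristic zero.
- Vectors are columns and covectors are rows, so that $x\varphi$ is the operator $y\mapsto\varphi(y)x$.
- $[a,b]=aba^{-1}b^{-1}$.
- A group is *linear over* a ring $R$ if it embeds in some $\mathrm{GL}_N(R)$. By induction of representations, this property passes from a finite index subgroup to the whole group.

# Part I. Preliminaries

## 1. Unipotent blocks

Let $E$ be a finite-dimensional $K$-vector space. For $B\in\mathrm{End}(E)$, let $u[B]$ be the automorphism $(y,z)\mapsto(y,z+By)$ of $E\oplus E$. The following rules are immediate.

**Lemma 1.1.**

1. $u[B]\,u[B']=u[B+B']$.
2. For $P,Q\in\mathrm{GL}(E)$, we have $(P\oplus Q)\,u[B]\,(P\oplus Q)^{-1}=u[QBP^{-1}]$.
3. The kernel and the image of $u[\mathrm{Id}]-1$ are both equal to $0\oplus E$.

**Notation 1.2.** If $T$ is an abelian group and $\ell:T\to K$ is a homomorphism, $J(\ell)$ denotes the representation $z\mapsto u[\ell(z)]$ of $T$ on $K^2$. We put
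$$p=\begin{pmatrix}0\\1\end{pmatrix},\qquad q=\begin{pmatrix}1&0\end{pmatrix}.$$

The vector $p$ and the covector $q$ are invariant in $J(\ell)$, and $q(p)=0$. Lemma 1.1(2) gives the rescaling property.

**Lemma 1.3.** *For $s\in K^\times$, the matrix $\mathrm{diag}(1,s)$ is an isomorphism $J(\ell)\to J(s\ell)$.*

## 2. Representations of graphs of groups

### 2.1. Reminders

We follow Serre [Se]. In a finite connected graph, each oriented edge $e$ has an origin $o(e)$ and a reverse $\bar e\neq e$. Loops are allowed. A graph of groups $\mathcal G$ consists of groups $G_v$, subgroups $T_e\subset G_{o(e)}$, and isomorphisms $\theta_e:T_{\bar e}\to T_e$ with $\theta_{\bar e}=\theta_e^{-1}$.

The *path group* is generated by the $G_v$ and the edges, subject to the relations
$$\bar e=e^{-1},\qquad e\,z\,e^{-1}=\theta_e(z)\quad(z\in T_{\bar e}).$$
The group $\pi_1(\mathcal G,v_0)$ consists of the products
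$$g_0\,e_1\,g_1\cdots e_k\,g_k,\tag{1}$$
where $e_1,\dots,e_k$ is a closed path at $v_0$, $g_0\in G_{v_0}$, and $g_i\in G_{o(\bar e_i)}$ for $i\geq1$. Such a word is *reduced* if there is no $i$ with $e_{i+1}=\bar e_i$ and $g_i\in T_{\bar e_i}$. A word which is not reduced can be shortened, so every element is represented by a reduced word.

**Definition 2.1.** A *representation* of $\mathcal G$ on $V=K^N$ consists of homomorphisms $\rho_v:G_v\to\mathrm{GL}(V)$ and elements $A_e\in\mathrm{GL}(V)$ such that
$$A_{\bar e}=A_e^{-1},\qquad A_e\,\rho_{o(\bar e)}(z)\,A_e^{-1}=\rho_{o(e)}(\theta_e z)\quad(z\in T_{\bar e}).$$

### 2.2. A criterion for linearity

The next statement is a variant of the arguments of [Ni, We, Sh]. We bend by transvections, so the edge groups need not act semisimply.

**Proposition 2.2.** *Let $(\rho_v,A_e)$ be a representation of $\mathcal G$ on $K^N$ in which every $\rho_v$ is injective. Suppose that for each oriented edge $e$ there are a nonzero vector $x_e$ and a nonzero covector $\varphi_e$ such that:*

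- **(a)** *$x_e$ and $\varphi_e$ are invariant under $\rho_{o(e)}(T_e)$;*
- **(b)** *$A_ex_{\bar e}=x_e$ and $\varphi_eA_e=\varphi_{\bar e}$;*
- **(c)** *if $o(e)=o(e')=v$ and $g\in G_v$, then $\varphi_{e'}(\rho_v(g)x_e)=0$ if and only if $e=e'$ and $g\in T_e$.*

*Then $\pi_1(\mathcal G,v_0)$ embeds in $\mathrm{GL}_N(K[\tau])$.*

*Proof.* Put $n_e=x_e\varphi_e$. By (c) with $g=1$, we have $n_e^2=0$. By (a), $n_e$ commutes with $\rho_{o(e)}(T_e)$. By (b), $n_e=A_en_{\bar e}A_e^{-1}$.

Choose signs $\varepsilon_e=\pm1$ with $\varepsilon_{\bar e}=-\varepsilon_e$, and set
$$A_e(\tau)=(1+\varepsilon_e\tau n_e)A_e=A_e+\varepsilon_e\tau\,x_e\varphi_{\bar e}.$$
Then
$$A_e(\tau)A_{\bar e}(\tau)=(1+\varepsilon_e\tau n_e)(1-\varepsilon_e\tau n_e)=1.$$
Moreover, $A_e(\tau)$ still conjugates $\rho_{o(\bar e)}(z)$ to $\rho_{o(e)}(\theta_ez)$. The $\rho_v$ and the $A_e(\tau)$ therefore define a homomorphism $\rho_\tau$ from the path group to $\mathrm{GL}_N(K[\tau])$.

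Let $\gamma\ne1$ be represented by a reduced word (1). If $k=0$, then $\rho_\tau(\gamma)=\rho_{v_0}(g_0)\neq1$. If $k\geq1$, the coefficient of $\tau^k$ in $\rho_\tau(\gamma)$ is
$$\pm\Big(\prod_{i=1}^{k-1}\varphi_{\bar e_i}\big(\rho(g_i)\,x_{e_{i+1}}\big)\Big)\cdot\big(\rho(g_0)x_{e_1}\big)\big(\varphi_{\bar e_k}\rho(g_k)\big),$$
where $\rho$ stands for the appropriate $\rho_v$. Since the word is reduced, (c) shows that each scalar factor is nonzero. The remaining factor is an operator of rank one. Hence $\rho_\tau(\gamma)$ is not constant in $\tau$, and in particular it is not $1$. ∎

We record a well-known special case [Ni].

**Corollary 2.3.** *The free product of two countable groups which are linear over $\mathbb R$ is linear over $\mathbb R$.*

*Proof.* Adding trivial summands, we may assume that both groups act faithfully on the same $\mathbb R^N$, with $N\geq2$, and that none of their nontrivial elements is scalar.

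A real vector space is not a countable union of proper subspaces. So there is a vector $x\ne 0$ which is an eigenvector of no nontrivial element $g$ of either group. For the same reason, there is a covector $\varphi\ne0$ with $\varphi(x)=0$ and $\varphi(gx)\neq0$ for all these $g$.

Apply Proposition 2.2 to a single edge with trivial edge group and $A_e=1$. Take for $K$ the countable subfield of $\mathbb R$ generated by all the coefficients involved. Then $K[\tau]$ embeds in $\mathbb R$. ∎

# Part II. Linearity of graph manifold groups

## 3. Definitions and statements

**Situation 3.1.** A closed connected manifold $M$ is obtained from finitely many products $\Sigma_v\times S^1$ by gluing their boundary tori in pairs. Each $\Sigma_v$ is a compact, connected, oriented surface of genus at least one, with nonempty boundary. On each glued torus, the $S^1$-fibres of the two sides are linearly independent in homology.

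We use the following standard fact.

**Lemma 3.2** ([KL2, Lemma 2.1]; see also [LW]). *Every graph manifold has a finite cover as in Situation 3.1.*

In Situation 3.1, $\pi_1(M)$ is the fundamental group of a graph of groups. The edges $e$ with origin $v$ correspond to the boundary components of $\Sigma_v$. We have $G_v=\pi_1(\Sigma_v)\times\langle f_v\rangle$, where $f_v$ is the fibre and
$$\pi_1(\Sigma_v)=\Big\langle a_1,b_1,\dots,a_g,b_g,\ (c_e)_{o(e)=v}\ \Big|\ [a_1,b_1]\cdots[a_g,b_g]\prod_{o(e)=v}c_e=1\Big\rangle.\tag{2}$$
Here $c_e$ is the oriented boundary loop, and $T_e=\langle c_e,f_v\rangle\simeq\mathbb Z^2$.

We identify $T_e$ with $T_{\bar e}$ through $\theta_e$ and write this group additively. Let $f_e$ denote $f_{o(e)}$, regarded as an element of $T_e$. By hypothesis, $(f_e,f_{\bar e})$ is a basis of $T_e\otimes\mathbb Q$. So there are unique rational numbers $\alpha_e,\beta_e$ with
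$$c_e=\alpha_ef_e+\beta_ef_{\bar e}.\tag{3}$$
Since $c_e$ and $f_e$ are independent, $\beta_e\neq0$.

**Definition 3.3.**

1. A *cusped representation* of $\Sigma_v$ is a homomorphism $w:\pi_1(\Sigma_v)\to\mathrm{SL}_2(\mathbb Z)$ whose projection to $\mathrm{PSL}_2(\mathbb R)$ is the holonomy of a complete hyperbolic structure of finite area on the interior of $\Sigma_v$. Each $w(c_e)$ then has trace $\pm2$. We call $w$ *unipotent* if all these traces equal $+2$.
2. A *balanced system of weights* in $K$ is a family of elements $t_e\in K^\times$ such that $t_{\bar e}=t_e^{-1}$ and, for every vertex $v$,
$$\sum_{o(e)=v}(2\alpha_e+\beta_et_e)=0.\tag{4}$$

The main theorem follows from two propositions, proved in §4 and §5 respectively.

**Proposition 3.4.** *In Situation 3.1, assume that each $\Sigma_v$ has a unipotent cusped representation, and that there is a balanced system of weights in $K$. Then $\pi_1(M)$ embeds in $\mathrm{GL}_6(K[\tau])$.*

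**Proposition 3.5.** *Every manifold as in Situation 3.1 has a cover of degree 8 which satisfies the hypotheses of Proposition 3.4 with $K=\mathbb Q$.*

**Theorem 3.6.** *If $M$ is a graph manifold, a finite index subgroup of $\pi_1(M)$ embeds in $\mathrm{GL}_6(\mathbb Q[\tau])$.*

*Proof.* Combine Lemma 3.2 with Propositions 3.5 and 3.4. ∎

**Example 3.7.** Consider the mapping torus of a Dehn twist about a nonseparating curve on a closed surface of genus at least two. There is one vertex and one pair of edges $e,\bar e$. For a suitable orientation of the fibre, $c_e=f_{\bar e}-f_e=-c_{\bar e}$. Thus $\alpha=-1$ and $\beta=1$ on both edges, and (4) reads
$$t_e+t_e^{-1}=4.$$
The solutions $2\pm\sqrt3$ are not roots of unity, so the possibility of rescaling a block is really used here.

## 4. Proof of Proposition 3.4

We build a representation $W_v\oplus U_v$ of each $G_v$, with $\dim W_v=2$ and $\dim U_v=4$.

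The summand $W_v$ is the cusped representation. It provides condition (c) of Proposition 2.2. However, it imposes a block on each boundary torus, and the neighbouring piece has to carry that block too. This is the purpose of $U_v$, which consists of two blocks along each torus. One is the block imposed by the neighbour. The other has slope $t_e$ and corrects a trace.

Let $(\lambda_e,\lambda_{\bar e})$ be the basis of linear forms on $T_e\otimes K$ dual to $(f_e,f_{\bar e})$, and put
$$\mu_e=\lambda_e+t_e\lambda_{\bar e}.$$
From (3) and $t_{\bar e}=t_e^{-1}$ we get
$$\lambda_e(c_e)=\alpha_e,\qquad\lambda_{\bar e}(c_e)=\beta_e,\qquad\mu_e(c_e)=\alpha_e+\beta_et_e,\qquad\mu_e=t_e\,\mu_{\bar e}.\tag{5}$$

### 4.1. Representations of the pieces

Let $W_v$ be the space $K^2$, on which $\pi_1(\Sigma_v)$ acts by a unipotent cusped representation and $f_v$ acts trivially.

**Lemma 4.1.** *Let $e,e'$ be edges with origin $v$.*

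1. *The restriction of $W_v$ to $T_e$ is isomorphic to $J(\lambda_{\bar e})$.*
2. *Let $L_e\subset W_v$ be the line fixed by $T_e$. For $g\in G_v$, we have $gL_e=L_{e'}$ if and only if $e=e'$ and $g\in T_e$.*

*Proof.* The element $c_e$ acts by a nontrivial unipotent matrix, which is conjugate to $u[\beta_e]$ because $\beta_e\ne0$. The element $f_e$ acts trivially, and $\lambda_{\bar e}(f_e)=0$. This proves (1).

The line $L_e$ is defined over $\mathbb Q$, and is the parabolic fixed point of $c_e$ on the boundary of the hyperbolic plane. Distinct boundary components of $\Sigma_v$ give inequivalent cusps. The stabiliser of $L_e$ in $\pi_1(\Sigma_v)$ is $\langle c_e\rangle$. This proves (2). ∎

**Lemma 4.2.** *There is a representation $U_v$ of $G_v$ on $K^2\oplus K^2$ in which $f_v$ acts by $u[\mathrm{Id}]$, and whose restriction to each $T_e$ with $o(e)=v$ is isomorphic to $J(\lambda_e)\oplus J(\mu_e)$.*

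*Proof.* Put $D_e=\mathrm{diag}(\alpha_e,\ \alpha_e+\beta_et_e)$. By (4), the sum of the $D_e$ over the edges with origin $v$ has trace zero. It therefore equals $\mathrm{diag}(s,-s)$ for some $s\in K$.

Let $P$ be the matrix exchanging the two coordinates of $K^2$, and let $B=\mathrm{diag}(s,0)$. Recall that $\Sigma_v$ has genus at least one. Assign
$$f_v\mapsto u[\mathrm{Id}],\qquad c_e\mapsto u[D_e],\qquad a_1\mapsto P\oplus P,\qquad b_1\mapsto u[B],$$
and send the other $a_i,b_i$ to the identity.

By Lemma 1.1, all these matrices commute with $u[\mathrm{Id}]$. The same lemma shows that $[a_1,b_1]$ is sent to
$$u[PBP^{-1}-B]=u[\mathrm{diag}(-s,s)].$$
So relation (2) holds, and we have a representation of $G_v$.

By (5), an element $z\in T_e$ acts by $u[\mathrm{diag}(\lambda_e(z),\mu_e(z))]$: it suffices to check this for $z=f_e$ and $z=c_e$. This is the representation $J(\lambda_e)\oplus J(\mu_e)$. ∎

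Let $\rho_v$ be the representation $W_v\oplus U_v$, on $V=K^6$. It is injective. Indeed, the kernel of $W_v$ is $\langle f_v\rangle$, and $f_v$ has infinite order on $U_v$.

### 4.2. Gluing

By Lemmas 4.1 and 4.2, we can choose for each $e$ an isomorphism of $T_e$-modules
$$\Psi_e:\ J(\lambda_{\bar e})\oplus J(\lambda_e)\oplus J(\mu_e)\longrightarrow W_{o(e)}\oplus U_{o(e)}$$
which maps the first summand onto $W_{o(e)}$ and the last two onto $U_{o(e)}$.

Define
$$S_e(y_1,y_2,y_3)=\big(y_2,\ y_1,\ \mathrm{diag}(1,t_e)\,y_3\big).$$
Since $\mu_e=t_e\mu_{\bar e}$, Lemma 1.3 shows that $S_e$ is an isomorphism of $T_e$-modules
$$J(\lambda_e)\oplus J(\lambda_{\bar e})\oplus J(\mu_{\bar e})\longrightarrow J(\lambda_{\bar e})\oplus J(\lambda_e)\oplus J(\mu_e),$$
that is, from the source of $\Psi_{\bar e}$ to the source of $\Psi_e$. Moreover, $S_{\bar e}=S_e^{-1}$. Hence the $\rho_v$ and the matrices
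$$A_e=\Psi_e\,S_e\,\Psi_{\bar e}^{-1}$$
form a representation of the graph of groups.

### 4.3. End of the proof

With Notation 1.2, set
$$x_e=\Psi_e(p,p,0),\qquad\varphi_e=(q,q,0)\,\Psi_e^{-1}.$$
These are nonzero and $T_e$-invariant, which is condition (a) of Proposition 2.2. The map $S_e$ fixes the vector $(p,p,0)$ and the covector $(q,q,0)$, which gives condition (b).

It remains to check (c). Let $o(e)=o(e')=v$ and $g\in G_v$. Decompose $x_e=x_e^W+x_e^U$ and $\varphi_{e'}=\varphi_{e'}^W+\varphi_{e'}^U$ along $W_v\oplus U_v$. Then
$$\varphi_{e'}(\rho_v(g)x_e)=\varphi_{e'}^W(g\,x_e^W)+\varphi_{e'}^U(g\,x_e^U).$$

*The second term is zero.* Since $f_v$ is central and fixes $x_e^U$, it fixes $g\,x_e^U$. By Lemma 1.1(3), this vector therefore lies in the image of $f_v-1$ acting on $U_v$. The covector $\varphi_{e'}^U$ is $f_v$-invariant, so it vanishes on that image.

*The first term vanishes exactly when required.* The vector $x_e^W$ spans $L_e$, and the kernel of $\varphi_{e'}^W$ in $W_v$ is $L_{e'}$. So the first term vanishes if and only if $gL_e=L_{e'}$. By Lemma 4.1(2), this happens if and only if $e=e'$ and $g\in T_e$.

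Thus (c) holds, and Proposition 2.2 embeds $\pi_1(M)$ in $\mathrm{GL}_6(K[\tau])$. ∎

## 5. Proof of Proposition 3.5

We pass to a cover in which every torus is repeated eight times. The eight weights on the copies of a torus are then enough to solve (4) on both of its sides, independently of the other tori. The same cover removes a sign obstruction to unipotent cusped representations.

**Lemma 5.1.** *Each $\Sigma_v$ has a cusped representation.*

*Proof.* Choose an ideal triangulation of the interior of $\Sigma_v$. Realise it by ideal hyperbolic triangles glued without shear, so that the inscribed circles of adjacent triangles touch. The resulting structure is complete and has finite area.

The lifted triangulation of the hyperbolic plane is isometric to the Farey tessellation, whose group of orientation preserving symmetries is $\mathrm{PSL}_2(\mathbb Z)$. So the holonomy can be taken in $\mathrm{PSL}_2(\mathbb Z)$. It lifts to $\mathrm{SL}_2(\mathbb Z)$ because $\pi_1(\Sigma_v)$ is free. ∎

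**Lemma 5.2.** *For all $A,B\in\mathbb Q$, there are $t_1,\dots,t_8\in\mathbb Q^\times$ with $\sum t_j=A$ and $\sum t_j^{-1}=B$.*

*Proof.* Choose $s\in\mathbb Q^\times$ such that $x=(A-2s)/3$ and $y=(B-2/s)/3$ are both nonzero. Take the eight numbers
$$s,\quad s,\quad 2x,\quad 2x,\quad -x,\quad \frac1{2y},\quad \frac1{2y},\quad -\frac1y.$$
Their sum is $2s+3x=A$, and the sum of their inverses is $2/s+3y=B$. ∎

*Proof of Proposition 3.5.* Choose a nonseparating simple closed curve $\delta_v$ in the interior of each $\Sigma_v$, and co-orient the tori $\delta_v\times S^1$. Algebraic intersection with their union defines a homomorphism $\pi_1(M)\to\mathbb Z/8$. It is trivial on every $T_e$ and surjective on every $\pi_1(\Sigma_v)$. Let $\widehat M$ be the associated cover.

The preimage of $\Sigma_v\times S^1$ is a connected product $\widehat\Sigma_v\times S^1$. If $\Sigma_v$ has genus $g$, then $\widehat\Sigma_v$ has genus $8g-7\geq1$. Each gluing torus has eight lifts, and each lift maps homeomorphically onto it, preserving the two fibres and the two boundary loops. Therefore $\widehat M$ is as in Situation 3.1, and the eight lifts $e_1,\dots,e_8$ of an edge $e$ satisfy
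$$\alpha_{e_j}=\alpha_e,\qquad\beta_{e_j}=\beta_e.$$

*Cusped representations.* Take a cusped representation of $\Sigma_v$, given by Lemma 5.1, and restrict it to $\pi_1(\widehat\Sigma_v)$. This is a cusped representation $w$ of $\widehat\Sigma_v$. The eight lifts of a boundary loop have the same trace, so the number of boundary loops of trace $-2$ is even.

By presentation (2) for $\widehat\Sigma_v$, there is then a character $\chi:\pi_1(\widehat\Sigma_v)\to\{\pm1\}$ whose value on each boundary loop is the sign of its trace. The representation $\chi w$ is cusped and unipotent.

*Weights.* For each pair $\{e,\bar e\}$ of edges of $M$, Lemma 5.2 gives $t_{e_1},\dots,t_{e_8}\in\mathbb Q^\times$ such that
$$\sum_jt_{e_j}=-\frac{16\alpha_e}{\beta_e},\qquad\sum_jt_{e_j}^{-1}=-\frac{16\alpha_{\bar e}}{\beta_{\bar e}}.$$
Give the reversed edges the inverse weights. The eight lifts of any oriented edge $e$ then contribute
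$$16\alpha_e+\beta_e\sum_jt_{e_j}=0$$
to the sum (4). So the system is balanced. ∎

# Part III. Applications

## 6. Finitely generated 3-manifold groups

**Theorem 6.1.** *If $M$ is a connected 3-manifold and $\pi_1(M)$ is finitely generated, then $\pi_1(M)$ is linear over $\mathbb R$.*

*Proof.* By Scott's core theorem [Sc], we may assume that $M$ is compact. If $M$ has boundary, its double retracts onto it, so $\pi_1(M)$ embeds in the group of a closed manifold. We may therefore assume that $M$ is closed and, after passing to a double cover, orientable. By the prime decomposition and Corollary 2.3, we may also assume that $M$ is prime.

By geometrisation (see [AFW, Chapter 1]), one of the following cases occurs.

1. *$M$ is Seifert fibred or a Sol manifold.* Then $\pi_1(M)$ is linear over $\mathbb Z$ (see [AFW]).
2. *$M$ is hyperbolic.* Then $\pi_1(M)\subset\mathrm{SO}(3,1)$.
3. *$M$ is irreducible and non-geometric, and has a hyperbolic JSJ piece.* By [PW2], $\pi_1(M)$ is virtually special, hence linear over $\mathbb Z$.
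4. *$M$ is a graph manifold.* Send $\tau$ to a transcendental real number. Theorem 3.6 then embeds a finite index subgroup of $\pi_1(M)$ in $\mathrm{GL}_6(\mathbb R)$, so $\pi_1(M)$ is linear over $\mathbb R$. ∎

General theorems on finitely generated linear groups now apply to all these groups. We mention two, due to Lipton and Zalcstein [LZ] and to Bou-Rabee and McReynolds [BM] respectively.

**Corollary 6.2.** *Let $\Gamma$ be a finitely generated 3-manifold group. Its word problem is solvable in logarithmic space. Moreover, there is a constant $C$ such that each nontrivial element of word length $n$ survives in a finite quotient of order at most $Cn^C$.*

## 7. Tubular groups

A tubular graph of groups is *primitive* if each $T_e$ is a maximal cyclic subgroup of $G_{o(e)}\simeq\mathbb Z^2$. In this case no equation has to be solved, because an element of an edge group is determined up to conjugacy by the number of blocks in which it acts nontrivially.

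**Proposition 7.1.** *Let $\mathcal G$ be a primitive tubular graph of groups. Let $m\geq2$ be such that, at each vertex, the subgroups $T_e$ take at most $m$ distinct values. Then $\pi_1(\mathcal G)$ embeds in $\mathrm{GL}_{2m+2}(\mathbb Q[\tau])$.*

*Proof.* At each vertex $v$, choose $m$ pairwise non-proportional nonzero forms $\ell_{v,1},\dots,\ell_{v,m}:G_v\to\mathbb Z$, in such a way that each $T_e$ with $o(e)=v$ is the kernel of one of them. This is possible by primitivity. The index of that form is unique, and we denote it by $i(e)$. Put
$$\rho_v=J(\ell_{v,1})\oplus\dots\oplus J(\ell_{v,m})\oplus\mathbb Q^2,$$
with trivial action on the last summand. Since $m\geq2$, the representation $\rho_v$ is injective.

*The vectors.* Choose rational numbers $s_e$, indexed by the oriented edges and pairwise distinct modulo $\mathbb Z$. Consider the four-dimensional space
$$Z_e=J(\ell_{o(e),i(e)})\oplus\mathbb Q^2,$$
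on which $T_e$ acts trivially. In its standard coordinates, put
$$x_e=(1,0,1,s_e)^{\mathsf T},\qquad\varphi_e=(0,1,-s_e,1),$$
and extend $\varphi_e$ by zero on the other blocks. Condition (a) of Proposition 2.2 holds.

For $o(e)=o(e')=v$ and $g\in G_v$, we compute
$$\varphi_{e'}(\rho_v(g)x_e)=\begin{cases}\ell_{v,i(e)}(g)+s_e-s_{e'}&\text{if }i(e)=i(e'),\\ s_e-s_{e'}&\text{otherwise.}\end{cases}$$
If $e\neq e'$, this number is not an integer, so it is nonzero. If $e=e'$, it vanishes exactly when $g\in T_e$. This is condition (c).

*The gluing.* A generator of $T_e$ acts on the sum of the other $m-1$ blocks with $m-1$ unipotent Jordan blocks of size two. The same holds on the side of $\bar e$. So these two sums are isomorphic as modules over the edge group.

In $Z_e$, the pair $(x_e,\varphi_e)$ consists of a nonzero vector and a nonzero covector which vanishes on it. Any two such pairs in spaces of the same dimension correspond under a linear isomorphism. Hence there is an isomorphism $Z_{\bar e}\to Z_e$ carrying $(x_{\bar e},\varphi_{\bar e})$ to $(x_e,\varphi_e)$.

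For one edge $e$ in each pair $\{e,\bar e\}$, let $A_e$ be the direct sum of these two isomorphisms, and put $A_{\bar e}=A_e^{-1}$. We obtain a representation of $\mathcal G$ satisfying (b), and Proposition 2.2 applies. ∎

**Theorem 7.2.** *For a tubular group $\Gamma$, the following are equivalent:*

1. *$\Gamma$ is residually finite;*
2. *$\Gamma$ is linear over $\mathbb Q[\tau]$;*
3. *$\Gamma$ is linear over some field.*

*Proof.* Clearly (2) implies (3), and (3) implies (1) by Malcev's theorem.

Assume (1). By [HWW], the edge groups of a residually finite tubular group are separable. We recall how this yields a primitive subgroup of finite index.

Let $T_e'$ be the maximal cyclic subgroup of $G_{o(e)}$ containing $T_e$. The index $[T_e':T_e]$ is finite. So separability gives a finite index normal subgroup $N$ of $\Gamma$ such that $T_e'\cap T_eN=T_e$ for all $e$. Then $N\cap T_e=N\cap T_e'$, and this is a maximal cyclic subgroup of $N\cap G_{o(e)}\simeq\mathbb Z^2$.

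Since $N$ is normal, the same holds for all the conjugates of these subgroups. The action of $N$ on the Bass–Serre tree therefore presents it as a primitive tubular group. Proposition 7.1 gives (2) for $N$, and hence for $\Gamma$. ∎

**Corollary 7.3.** *Gersten's group*
$$\langle a,b,c,t\mid tat^{-1}=a,\ \ tbt^{-1}=ba,\ \ tct^{-1}=ca^2\rangle$$
*embeds in $\mathrm{GL}_8(\mathbb Q[\tau])$.*

*Proof.* The relations can be rewritten as
$$[t,a]=1,\qquad b^{-1}tb=at,\qquad c^{-1}tc=a^2t.$$
So the group is tubular, with the single vertex group $\langle a,t\rangle\simeq\mathbb Z^2$. Its edge subgroups are generated by the three primitive elements $t$, $at$ and $a^2t$. Apply Proposition 7.1 with $m=3$. ∎

## References

[Ag] I. Agol, *The virtual Haken conjecture* (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013).

[AF] M. Aschenbrenner and S. Friedl, *3-manifold groups are virtually residually $p$*, Mem. Amer. Math. Soc. 225 (2013).

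[AFW] M. Aschenbrenner, S. Friedl and H. Wilton, *3-Manifold Groups*, EMS Series of Lectures in Mathematics, 2015.

[BM] K. Bou-Rabee and D. B. McReynolds, *Extremal behavior of divisibility functions*, Geom. Dedicata 175 (2015).

[Bu1] J. O. Button, *A 3-manifold group which is not four dimensional linear*, J. Pure Appl. Algebra 218 (2014).

[Bu2] J. O. Button, *Free by cyclic groups and linear groups with restricted unipotent elements*, Groups Complex. Cryptol. 9 (2017).

[DTV] A. Djament, A. Touzé and C. Vespa, *Décompositions à la Steinberg sur une catégorie additive*, arXiv, 2019.

[Do1] S. Douba, *Virtually unipotent curves in some non-NPC graph manifolds*, arXiv, 2021.

[Do2] S. Douba, *Proper CAT(0) actions of unipotent-free linear groups*, arXiv, 2021.

[Ge] S. M. Gersten, *The automorphism group of a free group is not a CAT(0) group*, Proc. Amer. Math. Soc. 121 (1994).

[He] J. Hempel, *Residual finiteness for 3-manifolds*, in Combinatorial Group Theory and Topology, Ann. of Math. Stud. 111, 1987.

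[HWW] N. Hoda, D. T. Wise and D. J. Woodhouse, *Residually finite tubular groups*, Proc. Roy. Soc. Edinburgh Sect. A 150 (2020).

[KL1] M. Kapovich and B. Leeb, *Actions of discrete groups on nonpositively curved spaces*, Math. Ann. 306 (1996).

[KL2] M. Kapovich and B. Leeb, *3-manifold groups and nonpositive curvature*, Geom. Funct. Anal. 8 (1998).

[Ki] R. Kirby (ed.), *Problems in low-dimensional topology*, in Geometric Topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. 2.2, 1997.

[Le] B. Leeb, *3-manifolds with(out) metrics of nonpositive curvature*, Invent. Math. 122 (1995).

[LZ] R. J. Lipton and Y. Zalcstein, *Word problems solvable in logspace*, J. ACM 24 (1977).

[Li] Y. Liu, *Virtual cubulation of nonpositively curved graph manifolds*, J. Topol. 6 (2013).

[LW] J. Luecke and Y.-Q. Wu, *Relative Euler number and finite covers of graph manifolds*, in Geometric Topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. 2.1, 1997.

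[Ni] V. L. Nisnevich, *Über Gruppen, die durch Matrizen über einem kommutativen Feld isomorph darstellbar sind*, Mat. Sbornik 8 (1940).

[PW1] P. Przytycki and D. T. Wise, *Graph manifolds with boundary are virtually special*, J. Topol. 7 (2014).

[PW2] P. Przytycki and D. T. Wise, *Mixed 3-manifolds are virtually special*, J. Amer. Math. Soc. 31 (2018).

[Sc] G. P. Scott, *Compact submanifolds of 3-manifolds*, J. London Math. Soc. (2) 7 (1973).

[Se] J.-P. Serre, *Trees*, Springer, 1980.

[Sh] P. B. Shalen, *Linear representations of certain amalgamated products*, J. Pure Appl. Algebra 15 (1979).

[We] B. A. F. Wehrfritz, *Generalized free products of linear groups*, Proc. London Math. Soc. (3) 27 (1973).

[Wi] D. T. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Ann. of Math. Stud. 209, 2021.
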